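```latex
\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\iso{\buildrel \sim\over\to}
\def\Gp{{\mathfrak{p}}}
\def\Gq{{\mathfrak{q}}}
\def\Gm{{\mathfrak{m}}}
\def\Gg{{\mathfrak{g}}}
\def\CA{{\mathcal{A}}}
\def\CF{{\mathcal{F}}}
\def\CK{{\mathcal{K}}}
\def\CL{{\mathcal{L}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\CU{{\mathcal{U}}}
\def\CW{{\mathcal{W}}}
\def\BC{{\mathbf{C}}}
\def\BQ{{\mathbf{Q}}}
\def\BR{{\mathbf{R}}}
\def\BZ{{\mathbf{Z}}}
\def\Bf{{\mathbf{f}}}
\def\Br{{\mathbf{r}}}
\def\tchi{{\tilde{\chi}}}
\def\Hom{\operatorname{Hom}\nolimits}
\def\Ext{\operatorname{Ext}\nolimits}
\def\Wh{\operatorname{Wh}\nolimits}
\def\ch{\operatorname{ch}\nolimits}
\def\hgt{\operatorname{ht}\nolimits}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
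\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Blocks of quantum groups at arbitrary roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a linkage class of finite-dimensional modules for Lusztig's
quantum group, over any given field and at any root of unity, depends only on
an affine Weyl group and a facet. Over $\BC$, we deduce that the
Kazhdan-Lusztig equivalence of highest weight categories holds at every
negative rational level. This proves Lusztig's character formula with no
restriction on the order of the root of unity. In positive characteristic, we
obtain that decomposition numbers and tilting multiplicities, indexed by
facets, do not depend on that order. The proofs rest on the unicity of a
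deformed category $\CO$.
\end{abstract}

\maketitle

\section{Introduction}
This paper compares the representations of quantum groups at different roots
of unity. Let $\zeta$ be a root of unity and $\ell$ the order of $\zeta^2$.
Lusztig conjectured \cite{Lu1,Lu2} that, over $\BC$, the simple
finite-dimensional modules for the quantum group at $\zeta$ have characters
given by affine Kazhdan-Lusztig polynomials, and that their category is
equivalent to a category of modules over an affine Lie algebra at negative
level. This is known for large $\ell$. We prove it for every $\ell$ and every
type (Theorem \ref{KLall} and Corollary \ref{formula}). The equivalence we
obtain is one of highest weight categories; tensor structures are not
considered.

\smallskip
These results come from a statement valid over any field (Theorem \ref{main}):
the category attached to an orbit of the affine Weyl group depends only on the
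root system of that group and on the facets met by the orbit. In particular,
the dilation $\lambda\mapsto N(\lambda+\rho)-\rho$ carries the linkage classes
for $\ell$ to equivalent linkage classes for $N\ell$, when $N$ is prime to the
lacing number. So small values of $\ell$ reduce to large ones.

\smallskip
The main idea is taken from Rouquier's work on rational Cherednik algebras
\cite{Rou}. A highest weight category is deformed until it becomes generically
semi-simple, and is mapped to a simpler category. Faithfulness modulo primes
then controls $\Hom$ and $\Ext^1$ over the deformation ring, and the category
is recovered from the images of its standard objects and their order
\cite[Proposition 4.42 and Theorem 4.49]{Rou}. Two categories can thus be
identified when no functor between them is at hand. We use this twice: for a
Whittaker functor on the category $\CO$ of the hybrid quantum group, and for
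the restriction from Lusztig's form to the hybrid form.

\medskip
In \S\ref{secparam}, we recall the two integral forms and attach a labelled
graph to an orbit of weights. In \S\ref{secVerma}, we show that a Whittaker
form does not vanish on singular vectors of Verma modules, in codimension at
most $2$ (Theorem \ref{nonvanishing}). This is the only place where we compute
in the quantum group, and no Frobenius morphism is needed.

\S\ref{secO} shows that the deformed category $\CO$ is determined by the
labelled graph (Theorems \ref{cover} and \ref{unicity}). In \S\ref{secfd}, we
locate the finite-dimensional modules inside it and derive the applications.
They include a bound, independent of $\ell$, beyond which the characteristic
of the field does not affect the restricted simple characters
(Corollary \ref{mixed}).

\medskip
The equivalence for large $\ell$ is due to Kazhdan and Lusztig
\cite{KL,Lu4}, and the affine character formula to Kashiwara and Tanisaki
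\cite{KT}. We use both. The ranges recorded in \cite[\S 7]{Ta} include all
$\ell$ in type $A$, but require $\ell\ge14,20,32$ in types $E_6,E_7,E_8$, and
$\ell$ large in the non-simply laced types. For odd $\ell$ larger than the
Coxeter number (prime to $3$ in type $G_2$), there are other proofs of the
character formula \cite{ABG,Fi3}, and independence of $\ell$ for the small
quantum group goes back to \cite{AJS}. In type $A$, comparisons between
different roots of unity are given in \cite{ChMi} and \cite{ElLo}. We are not
aware of an earlier treatment of all roots of unity in all types, in any
characteristic.

The hybrid form is due to Gaitsgory \cite{Ga}. Under restrictions on $\ell$,
its category $\CO$ over $\BC$ has been related to affine Lie algebras and
Hecke categories by Chen and Fu \cite{ChFu}, Situ \cite{Si} and Losev
\cite{Lo}. The last of these already combines a Whittaker functor with
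Rouquier's method, as refined in \cite{RSVV}. Our lattices on a labelled graph
are Fiebig's modules with a Verma flag \cite{Fi2}. The Whittaker form is that
of Feigin and Sevostyanov \cite{Be,Se}, and the use of formal powers of a
generator follows \cite{MFF}.

\section{Notations}
Let $\Gg$ be a simple complex Lie algebra, $\Phi\supset\Phi^+$ its roots and
positive roots, $\alpha_1,\ldots,\alpha_r$ the simple roots and $W$ the Weyl
group. We denote by $Q\supset Q_+$ the root lattice and its positive cone, by
$X\supset X_+$ the weights and dominant weights, and by $P$ Kostant's
partition function. The invariant form is normalized by $(\beta,\beta)=2$ for
short roots. We put $d_\beta=(\beta,\beta)/2$ and $D=\max_\beta d_\beta$.
Affine transformations act on weights by $w\cdot\mu=w(\mu+\rho)-\rho$.

Let $\CA=\BZ[v^{\pm1}]$, $v_\beta=v^{d_\beta}$ and $v_i=v_{\alpha_i}$. Base
change is denoted by a subscript. Given a prime ideal $\Gp$ of a commutative
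ring, $k(\Gp)$ is its residue field. All modules over quantum groups are
$X$-graded. A homogeneous vector is {\em singular} if it is killed by
$E_i^{(n)}$ for all $i$ and all $n>0$.

\section{Parameters for quantum groups}
\label{secparam}
\subsection{Definitions}
\subsubsection{Lusztig's form}
We follow \cite{Lu3}. Let $\Bf$ be the $Q_+$-graded $\BQ(v)$-algebra generated
by the $\theta_i$ subject to the quantum Serre relations, and $\Bf_\CA$ the
$\CA$-subalgebra generated by the divided powers. There is a twisted coproduct
$\Br$, a non-degenerate symmetric form $(\ |\ )$ and commuting twisted
derivations $\partial_i={}_ir$ and $\partial_i'=r_i$ \cite[\S1.2]{Lu3}. Putting
$y_i=(1-v_i^{-2})\theta_i$, we have
\begin{equation}
\label{adj}
(x|yy')=(\Br(x)|y\otimes y'),\quad (x|y_iy)=(\partial_ix|y),\quad
(x|yy_i)=(\partial_i'x|y).
\end{equation}

Let $U$ be the $\CA$-form of the modified quantum group. For $\lambda\in X_+$,
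let $V(\lambda)$ be the Weyl module and $\nabla(\lambda)$ the dual Weyl
module. The following facts hold with no condition on the value of $v$
(\cite[Chapters 27, 29, 31]{Lu3} and \cite{Do}).
\begin{itemize}
\item[(U1)] In a module of finite rank, a non-zero singular vector has a
dominant weight $\lambda$ and generates a quotient of $V(\lambda)$.
\item[(U2)] Over a field, the finite-dimensional modules form a highest weight
category with standard objects $V(\lambda)$ and costandard objects
$\nabla(\lambda)$, and $\ch V(\lambda)=\ch\nabla(\lambda)$. Every such module
is a module over a generalized $q$-Schur algebra. These are quotients of $U$,
free of finite rank and split quasi-hereditary over $\CA$, whose standard and
costandard modules are Weyl and dual Weyl modules.
\end{itemize}

\subsubsection{The hybrid form}
Let $A=\{y\in\Bf \mid (x|y)\in\CA\text{ for all }x\in\Bf_\CA\}$. This is a
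subalgebra containing the $y_i$. A PBW basis of $\Bf_\CA$ is orthogonal, and
the squared norms of its elements are inverses of products of terms
$1-v^{-2s}$ \cite[38.2.3, 41.1.4]{Lu3}. So $A_\gamma$ is free of rank
$P(\gamma)$, we have $A\subset\Bf_\CA$, and the two agree over a field where
$v$ is not a root of unity.

Let $T$ be the group algebra of $Q$ over $\CA$, with basis $\{z^\gamma\}$. Over
the field of fractions of $T$, consider the version of the modified quantum
group in which $K_\gamma1_\mu=z^\gamma v^{(\gamma,\mu)}1_\mu$ for $\gamma\in Q$
and $\mu\in X$ (here $K_{\alpha_i}$ is Lusztig's $\tilde K_i$). The
{\em hybrid form} $H$ is the $T$-span of the elements $y^-1_\mu x^+$, for
$y\in A$ and $x\in\Bf_\CA$. As $A$ and $\Bf_\CA$ are dual twisted bialgebras,
the commutation formula between $x^+$ and $y^-$ \cite[\S3.1]{Lu3} shows that
$H$ is a subalgebra. It has a triangular decomposition, and for $z=1$ it maps
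to $U$.

Let $S$ be a commutative $T$-algebra and $\nu\in X$. The Verma module
$\Delta_S(\nu)$ represents the singular vectors of weight $\nu$. It is free of
rank $1$ over $A_S$. When $S$ is a field, it has a unique simple quotient
$L_S(\nu)$. Up to a shift of grading, $\Delta_S(\nu)$ depends only on the
character $\chi:\gamma\mapsto z^\gamma v^{(\gamma,\nu)}$ of $Q$. We write it
then $M(\chi)$, and identify it with the $Q_+$-graded module $A_S$. By
\cite[3.1.6]{Lu3}, for $y$ of degree $\gamma$, we have
\begin{equation}
\label{Eaction}
E_i\,y=\frac{\chi(\alpha_i)v_i^{2-\la\gamma,\alpha_i^\vee\ra}\partial_i(y)-
\chi(\alpha_i)^{-1}\partial_i'(y)}{v_i-v_i^{-1}}.
\end{equation}
We put $\tchi(\gamma)=\chi(\gamma)v^{(\gamma,\rho)}$. For $w\in W$, we define
$w\cdot\chi$ by $\widetilde{w\cdot\chi}=\tchi\circ w^{-1}$.

\subsection{Roots of unity}
\subsubsection{Facets}
Let $k$ be a field and $\zeta\in k^\times$ a root of unity. Let $\ell$ be the
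order of $\zeta^2$ and $\ell_\beta=\ell/\gcd(\ell,d_\beta)$ that of
$\zeta^{2d_\beta}$. The vectors $\beta^*=\ell_\beta\beta$ form a root system
$\Phi^*$. It is isomorphic to $\Phi$ if $\ell$ is prime to $D$, and to
$\Phi^\vee$ otherwise.

Let $\CW$ be the group generated by the reflections
$$s_{\beta,n}:y\mapsto y-(\la y,\beta^\vee\ra-n)\beta\qquad
(\beta\in\Phi^+,\ n\in\ell_\beta\BZ)$$
of $\BR\otimes X$. This is the affine Weyl group of $\Phi^*$. The {\em facet}
of a weight $\mu$ is the facet for $\CW$ that contains $\mu+\rho$. It
determines the stabilizer of $\mu$ for the dot action, and whether $\mu$ is
dominant.

\subsubsection{Labels}
\label{labels}
Let $R$ be the completion of the group algebra $k[Q\oplus\BZ\delta]$ at its
augmentation ideal. This is a regular local ring, with maximal ideal $\Gm$ and
field of fractions $K$. We write $e^y$ for the elements of the group and put
$u=e^\delta$. We make $R$ a $T$-algebra by $v\mapsto\zeta u$ and
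$z^\gamma\mapsto e^\gamma$.

The {\em label} of a reflection $t=s_{\beta,n}$ is
$$a_t=e^{2(\beta+d_\beta n\delta)}-1\in R.$$
When $y$ runs over a subgroup of rank $s$, the elements $e^y-1$ generate an
ideal of height $s$. So {\em a prime of height $1$ contains $a_t$ for at most
one $t$}.

We draw an edge with label $a_t$ from $\nu$ to $t\cdot\nu$ whenever
$\la\nu+\rho,\beta^\vee\ra>n$. We write $\mu\uparrow\nu$ if there is an
oriented path, possibly empty, from $\nu$ to $\mu$. This is an order, refined
by the dominance order.

\subsection{Change of parameters}
\label{change}
Consider a second pair $(\Gg',\zeta')$ over the same field $k$. We use primes
for the objects attached to it. Let $\Omega$ be an orbit of $\CW$ on $X$ and
$\Omega'$ an orbit of $\CW'$ on $X'$, for the dot actions.

\begin{defi}
The orbits $\Omega$ and $\Omega'$ are {\em similar} if there are
$\lambda_0\in\Omega$, $\lambda_0'\in\Omega'$ and an isomorphism of root systems
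$\iota:\Phi^*\iso\Phi^{\prime*}$ preserving positive roots, such that
$\iota(\lambda_0+\rho)$ and $\lambda_0'+\rho'$ are in the same facet.
\end{defi}

In that case, we identify $\CW$ and $\CW'$ through $\iota$. We have a bijection
$\Omega\iso\Omega'$, $w\cdot\lambda_0\mapsto w\cdot\lambda_0'$, which we write
$\mu\mapsto\mu'$. It preserves facets, hence oriented edges and dominant
weights.

\begin{example}
\label{dilation}
Let $\Gg'=\Gg$ and $\ell'=N\ell$, with $N$ prime to $D$. Then
$\Phi^{\prime*}=N\Phi^*$. Every orbit $\Omega$ is similar to its image under
$\mu\mapsto N(\mu+\rho)-\rho$.
\end{example}

\begin{lemma}
\label{ringiso}
Given similar orbits, there is an isomorphism of $k$-algebras $R\iso R'$ that
identifies the ideals $(a_t)$ for all $t$, the ideals
$(z^\gamma-1)_{\gamma\in Q}$, and the ideals $(u-1)$.
\end{lemma}

\begin{proof}
Let $Z$ be the ring obtained from $\BZ$ by inverting the integers that are
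non-zero in $k$. The element $e^y\in1+\Gm$ is defined for
$y\in Z\otimes(Q\oplus\BZ\delta)$, and the ideal $(e^y-1)$ is unchanged when
$y$ is multiplied by a unit of $Z$. Each $\ell_\beta$ is a unit of $Z$, so
$Z\otimes Q=Z\Phi^*$.

For a short root $\beta^*$ of $\Phi^*$, the number $(\beta^*,\beta^*)/2$ is
$\ell^2$ if $\ell$ is prime to $D$, and $\ell^2/D$ otherwise. It is a unit of
$Z$ in both cases. So $\iota$ multiplies the invariant form by some
$c\in Z^\times$. Extend $\iota$ by $\delta\mapsto c\delta'$. This induces an
isomorphism $R\iso R'$. It has the required properties, since
$$\ell_\beta(\beta+d_\beta n\delta)=\beta^*+j\,\frac{(\beta^*,\beta^*)}{2}\,\delta
\quad\text{for }n=j\ell_\beta.\qedhere$$
\end{proof}

\section{Verma modules}
\label{secVerma}
\subsection{Linkage}
For $x\in(\Bf_\CA)_\g```\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\def\iso{\buildrel \sim\over\to}
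\def\Gp{{\mathfrak{p}}}
\def\Gq{{\mathfrak{q}}}
\def\Gm{{\mathfrak{m}}}
\def\Gg{{\mathfrak{g}}}
\def\CA{{\mathcal{A}}}
\def\CF{{\mathcal{F}}}
\def\CK{{\mathcal{K}}}
\def\CL{{\mathcal{L}}}
\def\CO{{\mathcal{O}}}
\def\CP{{\mathcal{P}}}
\def\CU{{\mathcal{U}}}
\def\CW{{\mathcal{W}}}
\def\BC{{\mathbf{C}}}
\def\BQ{{\mathbf{Q}}}
\def\BR{{\mathbf{R}}}
\def\BZ{{\mathbf{Z}}}
\def\Bf{{\mathbf{f}}}
\def\Br{{\mathbf{r}}}
\def\tchi{{\tilde{\chi}}}
\def\Hom{\operatorname{Hom}\nolimits}
\def\Ext{\operatorname{Ext}\nolimits}
\def\Wh{\operatorname{Wh}\nolimits}
\def\ch{\operatorname{ch}\nolimits}
\def\hgt{\operatorname{ht}\nolimits}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
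\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Blocks of quantum groups at arbitrary roots of unity}

\begin{abstract}
We show that a linkage class of finite-dimensional modules for Lusztig's
quantum group, over any given field and at any root of unity, depends only on
an affine Weyl group and a facet. Over $\BC$, we deduce that the
Kazhdan-Lusztig equivalence of highest weight categories holds at every
negative rational level. This proves Lusztig's character formula with no
restriction on the order of the root of unity. In positive characteristic, we
obtain that decomposition numbers and tilting multiplicities, indexed by
facets, do not depend on that order. The proofs rest on the unicity of a
deformed category $\CO$.
\end{abstract}

\maketitle

\section{Introduction}
This paper compares the representations of quantum groups at different roots
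of unity. Let $\zeta$ be a root of unity and $\ell$ the order of $\zeta^2$.
Lusztig conjectured \cite{Lu1,Lu2} that, over $\BC$, the simple
finite-dimensional modules for the quantum group at $\zeta$ have characters
given by affine Kazhdan-Lusztig polynomials, and that the finite-dimensional
modules form a category equivalent to one of modules over an affine Lie algebra
at negative level. This is known for large $\ell$. We prove it for every $\ell$
and every type (Theorem \ref{KLall} and Corollary \ref{formula}). The
equivalence we obtain is one of highest weight categories; tensor structures
are not considered.

\smallskip
These results come from a statement valid over any field (Theorem \ref{main}):
the category attached to an orbit of the affine Weyl group depends only on the
root system of that group and on the facets met by the orbit. In particular,
the dilation $\lambda\mapsto N(\lambda+\rho)-\rho$ carries the linkage classes
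for $\ell$ to equivalent linkage classes for $N\ell$, when $N$ is prime to the
lacing number. So small values of $\ell$ reduce to large ones.

\smallskip
The main idea is taken from Rouquier's work on rational Cherednik algebras
\cite{Rou}. A highest weight category is deformed until it becomes generically
semi-simple, and is mapped to a simpler category. Faithfulness modulo primes
then controls $\Hom$ and $\Ext^1$ over the deformation ring, and the category
is recovered from the images of its standard objects and their order
\cite[Proposition 4.42 and Theorem 4.49]{Rou}. Two categories can thus be
identified when no functor between them is at hand. We use this twice: for a
Whittaker functor on the category $\CO$ of the hybrid quantum group, and for
the restriction from Lusztig's form to the hybrid form.

\medskip
In \S\ref{secparam}, we recall the two integral forms and attach a labelled
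graph to an orbit of weights. In \S\ref{secVerma}, we show that a Whittaker
form does not vanish on singular vectors of Verma modules, in codimension at
most $2$ (Theorem \ref{nonvanishing}). This is the only place where we compute
in the quantum group, and no Frobenius morphism is needed.

\S\ref{secO} shows that the deformed category $\CO$ is determined by the
labelled graph (Theorems \ref{cover} and \ref{unicity}). In \S\ref{secfd}, we
locate the finite-dimensional modules inside it and derive the applications.
They include a bound, independent of $\ell$, beyond which the characteristic
of the field does not affect the restricted simple characters
(Corollary \ref{mixed}).

\medskip
The equivalence for large $\ell$ is due to Kazhdan and Lusztig
\cite{KL,Lu4}, and the affine character formula to Kashiwara and Tanisaki
\cite{KT}. We use both. The ranges recorded in \cite[\S 7]{Ta} include all
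$\ell$ in type $A$, but require $\ell\ge14,20,32$ in types $E_6,E_7,E_8$, and
$\ell$ large in the non-simply laced types. For odd $\ell$ larger than the
Coxeter number (prime to $3$ in type $G_2$), there are other proofs of the
character formula \cite{ABG,Fi3}, and independence of $\ell$ for the small
quantum group goes back to \cite{AJS}. In type $A$, comparisons between
different roots of unity are given in \cite{ChMi} and \cite{ElLo}. We are not
aware of an earlier treatment of all roots of unity in all types, in any
characteristic.

The hybrid form is due to Gaitsgory \cite{Ga}. Under restrictions on $\ell$,
its category $\CO$ over $\BC$ has been related to affine Lie algebras and
Hecke categories by Chen and Fu \cite{ChFu}, Situ \cite{Si} and Losev
\cite{Lo}. The last of these already combines a Whittaker functor with
Rouquier's method, as refined in \cite{RSVV}. Our lattices on a labelled graph
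are a version of Fiebig's modules with a Verma flag \cite{Fi2}. The Whittaker
form is that of Feigin and Sevostyanov \cite{Be,Se}, and the use of formal
powers of a generator follows \cite{MFF}.

\section{Notations}
Let $\Gg$ be a simple complex Lie algebra, $\Phi\supset\Phi^+$ its roots and
positive roots, $\alpha_1,\ldots,\alpha_r$ the simple roots and $W$ the Weyl
group. We denote by $Q\supset Q_+$ the root lattice and its positive cone, by
$X\supset X_+$ the weights and dominant weights, and by $P$ Kostant's
partition function. The invariant form is normalized by $(\beta,\beta)=2$ for
short roots. We put $d_\beta=(\beta,\beta)/2$ and $D=\max_\beta d_\beta$.
Affine transformations act on weights by $w\cdot\mu=w(\mu+\rho)-\rho$.

Let $\CA=\BZ[v^{\pm1}]$, $v_\beta=v^{d_\beta}$ and $v_i=v_{\alpha_i}$. Base
change is denoted by a subscript. Given a prime ideal $\Gp$ of a commutative
ring, $k(\Gp)$ is its residue field. All modules over quantum groups are
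$X$-graded. A homogeneous vector is {\em singular} if it is killed by
$E_i^{(n)}$ for all $i$ and all $n>0$.

\section{Parameters for quantum groups}
\label{secparam}
\subsection{Definitions}
\subsubsection{Lusztig's form}
We follow \cite{Lu3}. Let $\Bf$ be the $Q_+$-graded $\BQ(v)$-algebra generated
by the $\theta_i$ subject to the quantum Serre relations, and $\Bf_\CA$ the
$\CA$-subalgebra generated by the divided powers. There is a twisted coproduct
$\Br$, a non-degenerate symmetric form $(\ |\ )$ and commuting twisted
derivations $\partial_i={}_ir$ and $\partial_i'=r_i$ \cite[\S1.2]{Lu3}. Putting
$y_i=(1-v_i^{-2})\theta_i$, we have
\begin{equation}
\label{adj}
(x|yy')=(\Br(x)|y\otimes y'),\quad (x|y_iy)=(\partial_ix|y),\quad
(x|yy_i)=(\partial_i'x|y).
\end{equation}

Let $U$ be the $\CA$-form of the modified quantum group. For $\lambda\in X_+$,
let $V(\lambda)$ be the Weyl module and $\nabla(\lambda)$ the dual Weyl
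module. The following facts hold with no condition on the value of $v$
(\cite[Chapters 27, 29, 31]{Lu3} and \cite{Do}).
\begin{itemize}
\item[(U1)] In a module of finite rank, a non-zero singular vector has a
dominant weight $\lambda$ and generates a quotient of $V(\lambda)$.
\item[(U2)] Over a field, the finite-dimensional modules form a highest weight
category with standard objects $V(\lambda)$ and costandard objects
$\nabla(\lambda)$, and $\ch V(\lambda)=\ch\nabla(\lambda)$. Every such module
is a module over a generalized $q$-Schur algebra. These are quotients of $U$,
free of finite rank and split quasi-hereditary over $\CA$, whose standard and
costandard modules are Weyl and dual Weyl modules.
\end{itemize}

\subsubsection{The hybrid form}
Let $A=\{y\in\Bf \mid (x|y)\in\CA\text{ for all }x\in\Bf_\CA\}$. This is a
subalgebra containing the $y_i$. A PBW basis of $\Bf_\CA$ is orthogonal, and
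the squared norms of its elements are inverses of products of terms
$1-v^{-2s}$ \cite[38.2.3, 41.1.4]{Lu3}. So $A_\gamma$ is free of rank
$P(\gamma)$, we have $A\subset\Bf_\CA$, and the two agree over a field where
$v$ is not a root of unity.

Let $T$ be the group algebra of $Q$ over $\CA$, with basis $\{z^\gamma\}$. Over
the field of fractions of $T$, consider the version of the modified quantum
group in which $K_\gamma1_\mu=z^\gamma v^{(\gamma,\mu)}1_\mu$ for $\gamma\in Q$
and $\mu\in X$ (here $K_{\alpha_i}$ is Lusztig's $\tilde K_i$). The
{\em hybrid form} $H$ is the $T$-span of the elements $y^-1_\mu x^+$, for
$y\in A$ and $x\in\Bf_\CA$. As $A$ and $\Bf_\CA$ are dual twisted bialgebras,
the commutation formula between $x^+$ and $y^-$ \cite[\S3.1]{Lu3} shows that
$H$ is a subalgebra. It has a triangular decomposition, and for $z=1$ it maps
to $U$.

Let $S$ be a commutative $T$-algebra and $\nu\in X$. The Verma module
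$\Delta_S(\nu)$ represents the singular vectors of weight $\nu$. It is free of
rank $1$ over $A_S$. When $S$ is a field, it has a unique simple quotient
$L_S(\nu)$. Up to a shift of grading, $\Delta_S(\nu)$ depends only on the
character $\chi:\gamma\mapsto z^\gamma v^{(\gamma,\nu)}$ of $Q$. We write it
then $M(\chi)$, and identify it with the $Q_+$-graded module $A_S$. By
\cite[3.1.6]{Lu3}, for $y$ of degree $\gamma$, we have
\begin{equation}
\label{Eaction}
E_i\,y=\frac{\chi(\alpha_i)v_i^{2-\la\gamma,\alpha_i^\vee\ra}\partial_i(y)-
\chi(\alpha_i)^{-1}\partial_i'(y)}{v_i-v_i^{-1}}.
\end{equation}
We put $\tchi(\gamma)=\chi(\gamma)v^{(\gamma,\rho)}$. For $w\in W$, we define
$w\cdot\chi$ by $\widetilde{w\cdot\chi}=\tchi\circ w^{-1}$.

\subsection{Roots of unity}
\subsubsection{Facets}
Let $k$ be a field and $\zeta\in k^\times$ a root of unity. Let $\ell$ be the
order of $\zeta^2$ and $\ell_\beta=\ell/\gcd(\ell,d_\beta)$ that of
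$\zeta^{2d_\beta}$. The vectors $\beta^*=\ell_\beta\beta$ form a root system
$\Phi^*$. It is isomorphic to $\Phi$ if $\ell$ is prime to $D$, and to
$\Phi^\vee$ otherwise.

Let $\CW$ be the group generated by the reflections
$$s_{\beta,n}:y\mapsto y-(\la y,\beta^\vee\ra-n)\beta\qquad
(\beta\in\Phi^+,\ n\in\ell_\beta\BZ)$$
of $\BR\otimes X$. This is the affine Weyl group of $\Phi^*$. The {\em facet}
of a weight $\mu$ is the facet for $\CW$ that contains $\mu+\rho$. It
determines the stabilizer of $\mu$ for the dot action, and whether $\mu$ is
dominant.

\subsubsection{Labels}
\label{labels}
Let $R$ be the completion of the group algebra $k[Q\oplus\BZ\delta]$ at its
augmentation ideal. This is a regular local ring, with maximal ideal $\Gm$ and
field of fractions $K$. We write $e^y$ for the elements of the group and put
$u=e^\delta$. We make $R$ a $T$-algebra by $v\mapsto\zeta u$ and
$z^\gamma\mapsto e^\gamma$.

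The {\em label} of a reflection $t=s_{\beta,n}$ is
$$a_t=e^{2(\beta+d_\beta n\delta)}-1\in R.$$
When $y$ runs over a subgroup of rank $s$, the elements $e^y-1$ generate an
ideal of height $s$. So {\em a prime of height $1$ contains $a_t$ for at most
one $t$}.

We draw an edge with label $a_t$ from $\nu$ to $t\cdot\nu$ whenever
$\la\nu+\rho,\beta^\vee\ra>n$. We write $\mu\uparrow\nu$ if there is an
oriented path, possibly empty, from $\nu$ to $\mu$. This is an order, refined
by the dominance order.

\subsection{Change of parameters}
Consider a second pair $(\Gg',\zeta')$ over the same field $k$. We use primes
for the objects attached to it. Let $\Omega$ be an orbit of $\CW$ on $X$ and
$\Omega'$ an orbit of $\CW'$ on $X'$, for the dot actions.

\begin{defi}
The orbits $\Omega$ and $\Omega'$ are {\em similar} if there are
$\lambda_0\in\Omega$, $\lambda_0'\in\Omega'$ and an isomorphism of root systems
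$\iota:\Phi^*\iso\Phi^{\prime*}$ preserving positive roots, such that
$\iota(\lambda_0+\rho)$ and $\lambda_0'+\rho'$ are in the same facet.
\end{defi}

In that case, we identify $\CW$ and $\CW'$ through $\iota$. We have a bijection
$\Omega\iso\Omega'$, $w\cdot\lambda_0\mapsto w\cdot\lambda_0'$, which we write
$\mu\mapsto\mu'$. It preserves facets, hence oriented edges and dominant
weights.

\begin{example}
\label{dilation}
Let $\Gg'=\Gg$ and $\ell'=N\ell$, with $N$ prime to $D$. Then
$\Phi^{\prime*}=N\Phi^*$. Every orbit $\Omega$ is similar to its image under
$\mu\mapsto N(\mu+\rho)-\rho$.
\end{example}

\begin{lemma}
\label{ringiso}
Given similar orbits, there is an isomorphism of $k$-algebras $R\iso R'$ that
identifies the ideals $(a_t)$ for all $t$, the ideals
$(z^\gamma-1)_{\gamma\in Q}$, and the ideals $(u-1)$.
\end{lemma}

\begin{proof}
Let $Z$ be the ring obtained from $\BZ$ by inverting the integers that are
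non-zero in $k$. The element $e^y\in1+\Gm$ is defined for
$y\in Z\otimes(Q\oplus\BZ\delta)$, and the ideal $(e^y-1)$ is unchanged when
$y$ is multiplied by a unit of $Z$. Each $\ell_\beta$ is a unit of $Z$, so
$Z\otimes Q=Z\Phi^*$.

For a short root $\beta^*$ of $\Phi^*$, the number $(\beta^*,\beta^*)/2$ is
$\ell^2$ if $\ell$ is prime to $D$, and $\ell^2/D$ otherwise. It is a unit of
$Z$ in both cases. So $\iota$ multiplies the invariant form by some
$c\in Z^\times$. Extend $\iota$ by $\delta\mapsto c\delta'$. This induces an
isomorphism $R\iso R'$. It has the required properties, since
$\ell_\beta(\beta+d_\beta n\delta)=\beta^*+\frac j2(\beta^*,\beta^*)\delta$
for $n=j\ell_\beta$.
\end{proof}

\section{Verma modules}
\label{secVerma}
\subsection{Linkage}
For $x\in\Bf_\CA$ and $y\in A$ of degree $\gamma$, let $B_\gamma(x,y)$ be the
scalar $x^+y\in M(\chi)_0$. Over a field, the sum of the kernels of the
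$B_\gamma$ is the maximal proper submodule of $M(\chi)$.

\begin{prop}
\label{det}
Up to a unit of $\CA[\chi(\alpha_1)^{\pm1},\ldots,\chi(\alpha_r)^{\pm1}]$, we
have
$$\det B_\gamma=\prod_{\beta\in\Phi^+}\prod_{m\ge1}
\left(\tchi(\beta)^2v_\beta^{-2m}-1\right)^{P(\gamma-m\beta)}.$$
\end{prop}

\begin{proof}
By \cite[Proposition 1.9]{DCK}, this holds up to a monomial in $\chi$ and a
factor in $\BQ(v)^\times$. By (\ref{adj}) and (\ref{Eaction}), $B_\gamma(x,y)$
is a combination of monomials $\chi(\gamma-2\gamma')$ with $\gamma'\in Q_+$. The
coefficient of $\chi(\gamma)$ is $(\sigma x|y)$ times a power of $v$ depending
only on $\gamma$, where $\sigma$ reverses products of the $\theta_i$. This is a
perfect pairing between $\Bf_\CA$ and $A$. Comparing highest terms shows that
the factor is a unit of $\CA$.
\end{proof}

\begin{cor}
\label{linkage}
Let $S$ be a $T$-algebra which is a field. If $L_S(\mu)$ is a subquotient of
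$\Delta_S(\nu)$, then $\mu$ is reached from $\nu$ by a sequence of steps
$\eta\mapsto\eta-m\beta$, with $\beta\in\Phi^+$, $m\ge1$ and
$$z^{2\beta}v_\beta^{2(\la\eta+\rho,\beta^\vee\ra-m)}=1\quad\text{in }S.$$
When $S=k(\Gp)$ for a prime $\Gp$ of $R$, these steps are the edges with label
in $\Gp$.
\end{cor}

\begin{proof}
This is Jantzen's argument. Replace $z^\gamma$ by
$z^\gamma(1+\varepsilon)^{\hgt\gamma}$, over $S[[\varepsilon]]$. The
determinants become non-zero, and we get a Jantzen filtration of
$\Delta_S(\nu)$ whose first term is the maximal proper submodule. By
Proposition \ref{det}, the sum of the characters of its terms is a linear
combination of the $\ch\Delta_S(\nu-m\beta)$, for the steps starting at $\nu$.
So if $\mu\ne\nu$, then $L_S(\mu)$ occurs in one of those modules. We conclude
by induction on $\hgt(\nu-\mu)$.

For the last assertion, put $n=\la\eta+\rho,\beta^\vee\ra-m$. The element
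$z^{2\beta}v_\beta^{2n}-1$ of $R$ is a unit unless $\ell_\beta$ divides $n$.
When it does, this element is $a_t$ for $t=s_{\beta,n}$, and
$\eta-m\beta=t\cdot\eta$.
\end{proof}

\subsection{The Whittaker form}
\subsubsection{}
For $y\in A$ of degree $\sum_i n_i\alpha_i$, we put
$$\psi(y)=(\theta_1^{(n_1)}\cdots\theta_r^{(n_r)}\,|\,y)\in\CA.$$
The coproduct of such an ordered monomial is a sum of tensor products of
ordered monomials, with coefficients powers of $v$. So (\ref{adj}) gives, for
homogeneous $y$ and $y'$,
\begin{equation}
\label{mult}
\psi(yy')=v^{b(\deg y,\deg y')}\psi(y)\psi(y'),
\end{equation}
where $b(\sum m_i\alpha_i,\sum n_i\alpha_i)=
\sum_i d_{\alpha_i}m_in_i+\sum_{i<j}n_im_j(\alpha_i,\alpha_j)$.
Since $\psi(y_i)=1$, the map $\psi:A_\gamma\to\CA$ is onto for all
$\gamma\in Q_+$. It is an isomorphism if $\gamma$ is a multiple of a simple
root.

\subsubsection{Formal powers}
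We fix an index $i$ and put $y=y_i$.

\begin{lemma}
\label{injective}
Left multiplication by $y$ is injective on $A_S$, for any commutative
$\CA$-algebra $S$.
\end{lemma}

\begin{proof}
By (\ref{adj}), it is enough to show that $\partial_i$ is surjective on
$\Bf_\CA$. We have $\partial_i(\theta_i^{(n+1)}x)=v_i^n\theta_i^{(n)}x+
v_i^{2n+2}\theta_i^{(n+1)}\partial_i(x)$. By induction on the degree of $x$,
all the $\theta_i^{(n)}x$ are in the image.
\end{proof}

\begin{lemma}
\label{Theta}
Let $\gamma\in Q_+$. For $s$ large enough, there is an $\CA$-linear map
$\Theta_s(\tau):A_\gamma\to A_{\gamma+s\alpha_i}[\tau^{\pm1}]$ such that
$$y^{m+s}a=\bigl(\Theta_s(v_i^m)a\bigr)\,y^m\quad\text{for all }m\ge0
\text{ and }a\in A_\gamma.$$
\end{lemma}

\begin{proof}
Let $\mathsf L$ and $\mathsf R$ be left and right multiplication by $y$. Given
an integer $c\equiv\la\gamma,\alpha_i^\vee\ra\pmod2$, put
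$$D_p=\prod_{j=0}^{p-1}\frac{\mathsf L-v_i^{c+2j}\mathsf R}{v_i^{2j+2}-1}.$$

We show first that $D_p(A_\gamma)\subset A$. By (\ref{adj}), the transpose of
$D_p$ is obtained by replacing $\mathsf L,\mathsf R$ with
$\partial_i,\partial_i'$. By (\ref{Eaction}), this transpose is, up to a unit,
the operator $E_i^{(p)}:\Bf_{\gamma+p\alpha_i}\to\Bf_\gamma$ of a Verma module
of integral highest weight $\lambda$, where
$2\la\lambda,\alpha_i^\vee\ra=\la\gamma,\alpha_i^\vee\ra-c$. That operator
preserves $\Bf_\CA$, and the claim follows.

Next, we can choose $c$ and $p_0$ so that $D_p(A_\gamma)=0$ for $p\ge p_0$.
Indeed, consider conjugation by $y$ in the skew field of fractions of $\Bf$. It
fixes $\theta_i$. By the Serre relations, each $\theta_j$ with $j\ne i$ is a sum
of eigenvectors, for eigenvalues $v_i^n$ with
$n\equiv\la\alpha_j,\alpha_i^\vee\ra\pmod2$. So each element of $\Bf_\gamma$ is a
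sum of eigenvectors, for eigenvalues $v_i^n$ with $n$ bounded and
$n\equiv\la\gamma,\alpha_i^\vee\ra\pmod2$.

Newton's interpolation formula at the points $v_i^{c+2j}\mathsf R$ reads
$$\mathsf L^M=\sum_{p=0}^M v_i^{c(M-p)}
\prod_{j=0}^{p-1}\bigl(v_i^{2(M-j)}-1\bigr)\ \mathsf R^{M-p}D_p.$$
Taking $M=m+s$, with $s\ge p_0$, we see that the map
$$\Theta_s(\tau)=\sum_{p<p_0}\tau^cv_i^{c(s-p)}
\prod_{j=0}^{p-1}\bigl(\tau^2v_i^{2(s-j)}-1\bigr)\ \mathsf R^{s-p}D_p$$
has the required property.
\end{proof}

Let $s_i\in W$ be the simple reflection attached to $i$.

\begin{prop}
\label{reflect}
Let $S$ be an $\CA$-algebra which is a field, and let $\chi:Q\to S^\times$ be a
character. If $M(\chi)$ has a non-zero singular vector killed by $\psi$, then so
does $M(s_i\cdot\chi)$.
\end{prop}

\begin{proof}
Let $a$ be such a vector, of degree $\gamma$. Take $s$ large enough for all
degrees $\le\gamma$. Put $\tau=\tchi(\alpha_i)$ and view
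$\Theta_s=\Theta_s(\tau)$ as a map from $M(\chi)$ to $M(s_i\cdot\chi)$, in those
degrees. We claim that, in degree $\gamma$,
\begin{itemize}
\item[(a)] $\Theta_{s'}(\tau^{-1})\,\Theta_s=y^{s+s'}$ for $s'$ large;
\item[(b)] $\psi\circ\Theta_s$ is a multiple of $\psi$;
\item[(c)] $E_j^{(n)}\Theta_s=\Theta_sE_j^{(n)}$ for $j\ne i$;
\item[(d)] $y^nE_i^{(n)}\Theta_s=\sum_{p=0}^nc_{n,p}\,
\Theta_{s+n-p}E_i^{(n-p)}$, where
$$c_{n,p}=\qbin{n-s-1-\la\gamma,\alpha_i^\vee\ra}{p}_i\ \prod_{j=0}^{p-1}
v_i^{-1}\bigl(\tau v_i^{s-j}-\tau^{-1}v_i^{j-s}\bigr).$$
\end{itemize}
We prove these with $v$ and the $\chi(\alpha_j)$ as indeterminates. An identity
between Laurent polynomials in $\tau$ holds if it holds for $\tau=v_i^m$, for
all large $m$.

Lemma \ref{Theta} gives in this way
$\Theta_{s'}(\tau')\Theta_s(\tau)=\Theta_{s+s'}(\tau\tau')$, and
$\Theta_{s+s'}(1)=y^{s+s'}$. This proves (a). By (\ref{mult}),
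$\psi\circ\Theta_s$ vanishes on the kernel of the surjection
$\psi:A_\gamma\to\CA$, hence (b).

For $\tau=v_i^m$, the vector $y^m$ of $M(\chi)$ is singular, and
$x\mapsto xy^m$ is an embedding of modules $M(s_i\cdot\chi)\to M(\chi)$. It
turns $\Theta_s$ into left multiplication by $y^{m+s}$. So (c) holds because
$E_j$ commutes with $F_i$. The identity (d) is the relation
$$E_i^{(n)}F_i^{(M)}=\sum_p\qbin{n-M+h}{p}_iF_i^{(M-p)}E_i^{(n-p)},$$
valid where $K_{\alpha_i}$ acts by $v_i^h$, with $M=m+s$ and
$h=m-1-\la\gamma,\alpha_i^\vee\ra$. This proves the claim.

\smallskip
We now work over $S$ and put $a_n=E_i^{(n)}\Theta_sa$. By (a) and Lemma
\ref{injective}, we have $a_0\ne0$. As $a$ is singular, (d) gives
$y^na_n=c_{n,n}a_0$. From (b) and (\ref{mult}), we deduce $\psi(a_n)=0$. From
(c) and Lemma \ref{injective}, we deduce $E_j^{(n')}a_n=0$ for $j\ne i$ and
$n'>0$. Finally, $E_i^{(n')}a_n$ is a multiple of $a_{n+n'}$. So the last
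non-zero $a_n$ is a singular vector killed by $\psi$.
\end{proof}

\subsubsection{}
We can now prove the non-vanishing result.

\begin{thm}
\label{nonvanishing}
Let $\Gp$ be a prime of $R$ of height at most $2$ and let $\nu\in X$. Then
$\psi$ does not vanish on any non-zero singular vector of
$\Delta_{k(\Gp)}(\nu)$.
\end{thm}

\begin{proof}
Write $\Delta_{k(\Gp)}(\nu)=M(\chi)$. By Proposition \ref{reflect}, it is enough
to prove the statement for $M(w\cdot\chi)$, for one $w\in W$.

Assume $u-1\notin\Gp$. Then $v$ has infinite order in $k(\Gp)^\times$, so there
is a homomorphism $\varphi:k(\Gp)^\times\to\BQ$ with $\varphi(v)=1$. Replacing
$\chi$ by some $w\cdot\chi$, we may assume that the linear form
$\varphi\circ\tchi$ is $\le0$ on $\Phi^+$. No factor in Proposition \ref{det}
vanishes, so all singular vectors have degree $0$.

Assume $u-1\in\Gp$. Then $v=\zeta$ in $k(\Gp)$. If $\tchi(\beta)$ is a root of
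unity, then $e^{n\beta}-1\in\Gp$ for some $n>0$. Since $\Gp$ has height at most
$2$ and contains $e^\delta-1$, this happens for at most one positive root
$\beta$ (\S\ref{labels}). Replacing $\chi$ by some $w\cdot\chi$, we may assume
that no positive root other than a given simple root $\alpha_i$ has this
property. By Corollary \ref{linkage}, the degree of a singular vector is a
multiple of $\alpha_i$.

In both cases, $\psi$ is injective in the degrees that occur.
\end{proof}

\section{The deformed category $\CO$}
\label{secO}
We fix an orbit $\Omega$ and a total order $\preceq$ on $\Omega$ refining
$\uparrow$. Given $S$ a commutative $R$-algebra, a {\em flag} of an
$H_S$-module is a finite filtration whose quotients are Verma modules. Let
$\CF(\Omega)$ be the exact category of $H_R$-modules that have a flag with
highest weights in $\Omega$. We write $\Delta(\mu)$ for $\Delta_R(\mu)$ and
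$KM$ for $K\otimes_RM$.

\subsection{Flags}
\label{flags}
\begin{lemma}
\label{ext}
Let $\Gp$ be a prime of $R$ and $S=R_\Gp$.
\begin{enumerate}
\item The $\Delta_K(\mu)$ are simple and have no non-split extensions.
\item If $N$ is an $H_S$-module with a flag not involving $\Delta_S(\mu)$, then
$\Ext^1(\Delta_S(\mu),N)$ is the module of singular vectors of weight $\mu$ in
$KN/N$.
\item If $\Ext^1(\Delta_S(\mu),\Delta_S(\nu))\ne0$, then $\mu\ne\nu$ and there is
an oriented path from $\nu$ to $\mu$ with labels in $\Gp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider an extension of $\Delta(\mu)$ by $\Delta(\nu)$, over $S$ or over $K$. If
$\mu$ is not strictly below $\nu$ in the dominance order, any lift of the
generator is singular and the extension splits. Assume $\mu$ is strictly below
$\nu$. Over $K$, the pairings $B_\gamma$ are perfect. So we can choose the lift
$e$ with $x^+e=0$ for all $x$ of degree $\nu-\mu$. Each $E_i^{(n)}e$ with $n>0$
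is then in the kernel of the pairing on $\Delta_K(\nu)$, hence is zero. This
shows (1).

Assertion (2) follows from (1) and the sequence $0\to N\to KN\to KN/N\to0$.

For (3), there is a non-zero singular vector of weight $\mu$ in
$\Delta_S(\nu)\otimes f^{-1}S/S$ for some $f\ne0$. Filter $f^{-1}S/S$ by modules
$S/\Gq S$, with $\Gq\subset\Gp$ prime. We get a non-zero singular vector of
weight $\mu$ in some $\Delta_{k(\Gq)}(\nu)$, and Corollary \ref{linkage}
applies.
\end{proof}

Let $M\in\CF(\Omega)$. We have an isotypic decomposition
$KM=\bigoplus_\mu(KM)^\mu$. Put
\begin{equation}
\label{layers}
M^{\succeq\mu}=M\cap\bigoplus_{\nu\succeq\mu}(KM)^\nu,\qquad
M^{[\mu]}=M^{\succeq\mu}/M^{\succ\mu}.
\end{equation}
By Lemma \ref{ext} (3), a flag can be reordered according to $\preceq$. So the
{\em layer} $M^{[\mu]}$ is a direct sum of copies of $\Delta(\mu)$.

A complex $0\to N\to E\to M\to0$ in $\CF(\Omega)$ is exact if and only if it is
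exact on each layer. One implication is formal. For the other, the inverse
image of $M^{\succeq\mu}$ in $E/N^{\succeq\mu}$ is an extension of
$M^{\succeq\mu}$ by $N/N^{\succeq\mu}$, which splits by Lemma \ref{ext} (3). It
follows that $E^{\succeq\mu}$ is an extension of $M^{\succeq\mu}$ by
$N^{\succeq\mu}$, and similarly for $\succ\mu$.

\subsection{The Whittaker functor}
\subsubsection{}
Fix $\nu_0\in\Omega$. Given $M$ an $H_S$-module with weights in $\nu_0+Q$, let
$\Wh(M)$ be the quotient of $M$ by the $S$-span of the elements
$$a\,m-v^{b(\deg a,\,\nu_0-\mu)}\psi(a)\,m\qquad
(a\in A\text{ homogeneous},\ m\in M_\mu).$$
We denote by $\bar m$ the image of $m$. By (\ref{mult}), we have
$\Wh(\Delta_S(\nu))=S$, and on each weight space the map $m\mapsto\bar m$ is
$\psi$ times a power of $v$. The functor $\Wh$ commutes with base change. It is
exact on modules with a flag, as those are free graded $A_S$-modules.

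\begin{lemma}
\label{faithful}
Let $\Gp$ be a prime of height at most $2$. Consider $H_{k(\Gp)}$-modules that
have a flag with highest weights in $\Omega$. The map $m\mapsto\bar m$ is
injective on singular vectors of a given weight, and $\Wh$ is faithful.
\end{lemma}

\begin{proof}
Let $m\ne0$ be singular, and consider the smallest term of a flag that contains
it. The image of $m$ in the top quotient of that term is a non-zero singular
vector of a Verma module. So $\bar m\ne0$, by Theorem \ref{nonvanishing} and
exactness.

Let $g:M\to N$ be non-zero. On the smallest term of a flag of $M$ that is not
killed by $g$, it factors through a Verma module. The image of the generator is
a non-zero singular vector, hence $\Wh(g)\ne0$.
\end{proof}

\begin{lemma}
\label{rankone}
Let $\Gp$ be a prime of height $1$ containing $a_t$, and consider an edge from
$\nu\in\Omega$ to $\mu=t\cdot\nu$. Then $m\mapsto\bar m$ maps the singular
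vectors of weight $\mu$ in $\Delta_K(\nu)/\Delta_{R_\Gp}(\nu)$ isomorphically
onto $a_t^{-1}R_\Gp/R_\Gp$.
\end{lemma}

\begin{proof}
By Proposition \ref{det} and \S\ref{labels}, over $R_\Gp$ the determinant of the
pairing is $a_t$ times a unit in weight $\mu$, and it is a unit in all higher
weights. So the singular vectors in question are exactly the kernel of the
pairing in weight $\mu$, with coefficients in $K/R_\Gp$. They form a module of
the same length as $R_\Gp/(a_t)$. The map to $K/R_\Gp$ is injective on the socle
of this module (Lemma \ref{faithful}), and $K/R_\Gp$ has a unique submodule of
each finite length.
\end{proof}

\subsubsection{Lattices}
We now define a category that involves only the labelled graph. Given $\Gp$ of
height $1$, a family $(c_\mu)\in R_\Gp^\Omega$ is {\em admissible} if
$c_\mu-c_{t\cdot\mu}\in a_tR_\Gp$ for all $\mu$ and all reflections $t$. This is
a condition for at most one $t$.

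\begin{defi}
An object of $\CL(\Omega)$ is a free $R$-module $M$ of finite rank, together
with a decomposition $KM=\bigoplus_{\mu\in\Omega}(KM)^\mu$, such that
\begin{itemize}
\item the layers $M^{[\mu]}$, defined by (\ref{layers}), are free over $R$;
\item for every $\Gp$ of height $1$ and every admissible family, $M_\Gp$ is
stable under the operator acting by $c_\mu$ on $(KM)^\mu$.
\end{itemize}
Morphisms are the $R$-linear maps compatible with the decompositions. A complex
$0\to N\to E\to M\to0$ is exact if it is exact on each layer.
\end{defi}

The next result is the analogue of the deformation principle
\cite[Proposition 4.42]{Rou}.

\begin{thm}
\label{cover}
The functor $\Wh$ induces an equivalence of exact categories
$\CF(\Omega)\iso\CL(\Omega)$.
\end{thm}

\begin{proof}
Let $M\in\CF(\Omega)$. By exactness, $\Wh(M)$ is free and
$\Wh(M)^{[\mu]}=\Wh(M^{[\mu]})$. Let $\Gp$ have height $1$. By Lemma \ref{ext}
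(3), $M_\Gp$ is a direct sum of modules whose flags involve either a single
weight, or the two ends $\nu$ and $\mu=t\cdot\nu$ of an edge with
$a_t\in\Gp$. A summand of the second kind is generated by a sum $N$ of copies
of $\Delta_{R_\Gp}(\nu)$ and by vectors $m+n$, with $m\in(KM)^\mu$ and
$n\in a_t^{-1}N$ (Lemmas \ref{ext} (2) and \ref{rankone}). So $M_\Gp$ is stable
under admissible families, and $\Wh(M)\in\CL(\Omega)$. By \S\ref{flags}, $\Wh$
preserves and reflects exact sequences.

\smallskip
We show that $\Wh$ is fully faithful. Over $K$, this follows from Lemma
\ref{ext} (1). It remains to show that a morphism $g:KM\to KN$ maps $M$ to $N$
if $\Wh(g)$ maps $\Wh(M)$ to $\Wh(N)$. As $N$ is free over $R$, this can be
checked at each prime $\Gp$ of height $1$. Let $\pi$ be a uniformizer of $R_\Gp$
and $n\ge0$ minimal with $\pi^ng(M_\Gp)\subset N_\Gp$. If $n>0$, the reduction
of $\pi^ng$ modulo $\Gp$ is non-zero and is killed by $\Wh$. This contradicts
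Lemma \ref{faithful}.

\smallskip
We show that $M'\in\CL(\Omega)$ is in the image, by induction on its rank. Let
$\mu$ be the smallest weight with $(KM')^\mu\ne0$. We may assume
$M^{\prime\succ\mu}=\Wh(N)$, with $N\in\CF(\Omega)$. The lattice $M'$ is spanned
by $\Wh(N)$ and by vectors $e_j+n'_j$, $1\le j\le d$, where $(e_j)$ is a basis
of $(KM')^\mu$ and $n_j'\in K\Wh(N)$. It is enough to prove the following, for
$n'=n'_j$:
\begin{itemize}
\item[$(*)$] there is $n\in KN_\mu$, singular modulo $N$, with
$\bar n-n'\in\Wh(N)$.
\end{itemize}
Indeed, such vectors define an extension $M$ of $\Delta(\mu)^d$ by $N$ (Lemma
\ref{ext} (2)), and $\Wh(M)\simeq M'$.

Let us check $(*)$ after localization at $\Gp$ of height $1$. Assume first that
$\mu$ is not joined to a highest weight of the flag of $N$ by an edge with label
in $\Gp$. The projection of $KM'$ onto $(KM')^\mu$ is given by an admissible
family. So $n'\in\Wh(N)_\Gp$ and we take $n=0$. Assume now there is such an
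edge, with label $a_t$ and other end $\nu$. It goes from $\nu$ to $\mu$, as
$\nu\succ\mu$. We have $N_\Gp=\Delta_{R_\Gp}(\nu)^{d'}\oplus N''$, where $N''$ does
not involve $\nu$. The projection onto the components $\mu$ and $\nu$ is
admissible, and so is $a_t$ times the projection onto the component $\nu$. So
$$n'\in a_t^{-1}\Wh\bigl(\Delta_{R_\Gp}(\nu)^{d'}\bigr)\oplus\Wh(N''),$$
and Lemma \ref{rankone} provides $n$.

To pass from height $1$ to $R$, consider the map of free modules of finite rank
$$\phi:N_\mu\to\bigoplus_{i,\ s>0}N_{\mu+s\alpha_i}\oplus\Wh(N),\qquad
n\mapsto\bigl((E_i^{(s)}n)_{i,s},\ \bar n\bigr).$$
Let $C$ be its cokernel. By Lemma \ref{faithful}, $\phi\otimes k(\Gp)$ is
injective when $\Gp$ has height at most $2$. So $\phi$ is injective, $C$ has
projective dimension at most $1$, and $C_\Gp$ is free for those $\Gp$. If $\Gp$
has height at least $3$, then $C_\Gp$ has depth at least $2$, by the
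Auslander-Buchsbaum formula. So $C$ is reflexive: it is the intersection in $KC$
of the $C_\Gp$, for $\Gp$ of height $1$. Now $(*)$ says that the class of
$(0,n')$ in $KC$ lies in $C$, and we have shown that it lies in each such
$C_\Gp$.
\end{proof}

\subsection{Unicity}
\label{secunicity}
Let $\Gamma$ be an ideal of $(\Omega,\uparrow)$ generated by finitely many
elements. Let $\CO[\Gamma]$ be the category of $H_R$-modules with weights in
$\Gamma-Q_+$ and all of whose simple subquotients are of the form $L_k(\mu)$,
with $\mu\in\Gamma$. It is closed under subquotients, extensions and direct
sums. We denote by $\CO(\Omega)$ the union of the $\CO[\Gamma]$.

By the Artin-Rees Lemma applied to a weight space, a simple subquotient of
$\Delta(\nu)$ is a subquotient of some $\Delta(\nu)/\Gm^n\Delta(\nu)$, hence of
$\Delta_k(\nu)$. So, by Corollary \ref{linkage}, $\CO[\Gamma]$ contains the
category $\CF[\Gamma]$ of modules that have a flag with highest weights in
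$\Gamma$.

\begin{lemma}
\label{proj}
The projective objects of the exact category $\CF[\Gamma]$ form a generating
family of finitely generated projective objects of $\CO[\Gamma]$. Every object
of $\CF[\Gamma]$ is a quotient of one of them, with kernel in $\CF[\Gamma]$.
\end{lemma}

\begin{proof}
Let $\mu\in\Gamma-Q_+$. The largest quotient of $H_R1_\mu$ with weights in
$\Gamma-Q_+$ represents $M\mapsto M_\mu$ on modules with such weights. By the
triangular decomposition, it has a flag with top quotient $\Delta(\mu)$. By
Lemma \ref{ext} (3), we can reorder the flag so that the $\Delta(\nu)$ with
$\nu\notin\Gamma$ make up a submodule. That submodule has no non-zero map to an
object of $\CO[\Gamma]$. So the corresponding quotient $P_\mu$ is in
$\CF[\Gamma]$ and represents $M\mapsto M_\mu$ on $\CO[\Gamma]$. The $P_\mu$ are
thus finitely generated projective generators of $\CO[\Gamma]$.

For $\mu\in\Gamma$, the kernel of $P_\mu\to\Delta(\mu)$ is in $\CF[\Gamma]$. By
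the horseshoe lemma, every object of $\CF[\Gamma]$ is a quotient of a finite sum
of $P_\mu$'s with kernel in $\CF[\Gamma]$. In particular, a projective object of
$\CF[\Gamma]$ is a direct summand of such a sum.
\end{proof}

\begin{thm}
\label{unicity}
Let $\Omega$ and $\Omega'$ be similar orbits. Identify $R$ and $R'$ by Lemma
\ref{ringiso}. There is an $R$-linear equivalence
$G:\CO(\Omega)\iso\CO(\Omega')$ with $G\Delta(\mu)\simeq\Delta(\mu')$ for all
$\mu\in\Omega$.
\end{thm}

\begin{proof}
Transport $\preceq$ to $\Omega'$. Then $\CL(\Omega)=\CL(\Omega')$. Theorem
\ref{cover} gives an equivalence of exact categories
$G:\CF(\Omega)\iso\CF(\Omega')$ sending $\Delta(\mu)$ to $\Delta(\mu')$. It
restricts to an equivalence between the categories $\CP$ and $\CP'$ of
projective objects of $\CF[\Gamma]$ and $\CF[\Gamma']$.

By Lemma \ref{proj}, $\CO[\Gamma]$ is the category of modules over $\CP$. So we
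obtain an equivalence $\CO[\Gamma]\iso\CO[\Gamma']$. It agrees with $G$ on
$\CF[\Gamma]$, by the second assertion of that Lemma. It is determined by this
property, being exact and compatible with direct sums. These equivalences are
therefore compatible along an increasing sequence of ideals with union
$\Omega$.
\end{proof}

\section{Finite-dimensional modules}
\label{secfd}
\subsection{Restriction}
Let $\Lambda=R/(z^\gamma-1)_{\gamma\in Q}=k[[\varpi]]$, where $\varpi=u-1$. The
morphism $H_\Lambda\to U_\Lambda$ becomes an isomorphism when $\varpi$ is
inverted. Through it, we view $U_\Lambda$-modules as $H_R$-modules. By a
{\em $U$-lattice} we mean a $U_\Lambda$-module that is free of finite rank over
$\Lambda$. It is {\em good} if it is filtered by modules
$\nabla_\Lambda(\lambda)$.

Let $\CU_\zeta$ be the category of finite-dimensional $U_k$-modules and
$L_\zeta(\lambda)$ its simple object of highest weight $\lambda$. Let
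$\CU_\zeta(\Omega)$ be the subcategory of modules whose composition factors have
highest weight in $\Omega$.

\subsubsection{}
The module $\nabla_\Lambda(\lambda)[\varpi^{-1}]$ is simple, and
finite-dimensional modules over $U_\Lambda[\varpi^{-1}]$ are semi-simple. Indeed,
the only labels that vanish in $\Lambda$ are those of the reflections of $W$. So
distinct dominant weights are not linked over $k((\varpi))$ (Corollary
\ref{linkage}), and we conclude by (U2).

It follows that the image of $\Delta_\Lambda(\lambda)\to\nabla_\Lambda(\lambda)$
contains $\varpi^n\nabla_\Lambda(\lambda)$ for some $n$. So
$\nabla_\Lambda(\lambda)$ is a subquotient of $\Delta(\lambda)$. In particular,
if $L_\zeta(\mu)$ occurs in $\nabla_k(\lambda)$, then $\mu\uparrow\lambda$. By
(U2), we get $\CU_\zeta=\bigoplus_\Omega\CU_\zeta(\Omega)$. This is Andersen's
linkage principle \cite{An}.

\begin{lemma}
\label{ff}
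Let $S=\Lambda/\varpi^n$ and let $M$, $N$ be $U_S$-modules, free of finite rank
over $S$. Every morphism of $H_S$-modules $M\to N$ is a morphism of
$U_S$-modules.
\end{lemma}

\begin{proof}
Such a morphism is a singular vector of weight $0$ in the $U_S$-module
$\Hom_S(M,N)$. By (U1), it generates a quotient of the trivial module.
\end{proof}

We apply the deformation principle a second time.

\begin{lemma}
\label{extclosed}
Every extension of $H_\Lambda$-modules $0\to N\to E\to M\to0$ between
$U$-lattices is an extension of $U$-lattices.
\end{lemma}

\begin{proof}
The sequence splits when $\varpi$ is inverted. So there are $n$ and a morphism of
$H_\Lambda$-modules $g:M/\varpi^nM\to\varpi^{-n}N/N$ such that $E$ is the module
of pairs $(x,m)\in\varpi^{-n}N\oplus M$ with $x+N=g(m)$. By Lemma \ref{ff}, this
module is stable under $U_\Lambda$.
\end{proof}

\begin{lemma}
\label{carnabla}
Let $\lambda\in X_+$. Up to isomorphism, $\nabla_\Lambda(\lambda)$ is the only
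$H_\Lambda$-stable $\Lambda$-lattice $N$ in
$\nabla_\Lambda(\lambda)[\varpi^{-1}]$ such that
$\Hom(\Delta(\mu),N/\varpi N)=0$ for all $\mu\ne\lambda$.
\end{lemma}

\begin{proof}
The lattice $\nabla_\Lambda(\lambda)$ has this property, by (U1) and (U2). Let
$N$ have it, and let $m\in N[\varpi^{-1}]$ be homogeneous and not in $N$. Take
$n$ minimal with $\varpi^nm\in N$. Some $x^+$ sends the image of $\varpi^nm$ in
$N/\varpi N$ to a non-zero singular vector, necessarily of weight $\lambda$. So
$x^+m$ has weight $\lambda$ and is not in $N_\lambda$. Therefore $N$ consists of
the $m$ such that the component of weight $\lambda$ of $x^+m$ is in $N_\lambda$
for all $x\in\Bf_\CA$. It is determined by $N_\lambda$, which is free of rank
$1$.
\end{proof}

\subsection{Comparison}
The following is our main result. The field $k$ is arbitrary.

\begin{thm}
\label{main}
Let $\Omega$ and $\Omega'$ be similar orbits, for $(\Gg,\zeta)$ and
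$(\Gg',\zeta')$. There is a $k$-linear equivalence
$\CU_\zeta(\Omega)\iso\CU_{\zeta'}(\Omega')$ that sends the simple, Weyl, dual
Weyl and indecomposable tilting modules of highest weight $\lambda$ to those of
highest weight $\lambda'$.
\end{thm}

\begin{proof}
Let $G$ be given by Theorem \ref{unicity}. By Lemma \ref{ringiso}, it preserves
$H_\Lambda$-modules and commutes with reduction modulo $\varpi$.

Let $\lambda\in\Omega\cap X_+$ and $N=G\nabla_\Lambda(\lambda)$. The module
$\nabla_\Lambda(\lambda)$ has no $\varpi$-torsion, each of its non-zero
submodules contains $\varpi^n\nabla_\Lambda(\lambda)$ for some $n$, and it
receives a non-zero map from $\Delta(\lambda)$. So $N$ has the same properties,
with $\lambda'$ in place of $\lambda$. It follows that $N[\varpi^{-1}]$ is the
simple module of highest weight $\lambda'$, which is
$\nabla_\Lambda(\lambda')[\varpi^{-1}]$, and that $N$ is a $\Lambda$-lattice in
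it. We have $\Hom(\Delta(\eta),N/\varpi N)=0$ for $\eta\in\Omega'-\{\lambda'\}$
because $G$ is an equivalence, and for $\eta\notin\Omega'$ because
$N\in\CO(\Omega')$. By Lemma \ref{carnabla}, we obtain
$N\simeq\nabla_\Lambda(\lambda')$. Lemma \ref{extclosed} shows now that $G$ sends
good $U$-lattices in $\CO(\Omega)$ to good $U'$-lattices.

Let $M\in\CU_\zeta(\Omega)$. It is a module over a generalized $q$-Schur algebra,
and the blocks of that algebra lift to $\Lambda$. The $\Lambda$-dual of a block
is a good lattice, and its reduction is an injective cogenerator. So $M$ is the
kernel of a morphism $N_0/\varpi N_0\to N_1/\varpi N_1$, where $N_0$ and $N_1$
are good $U$-lattices in $\CO(\Omega)$. The image of this morphism under $G$ is a
morphism in $\CU_{\zeta'}(\Omega')$, by Lemma \ref{ff}. So $GM$ is the
restriction of an object of $\CU_{\zeta'}(\Omega')$.

By Lemma \ref{ff}, $\CU_\zeta(\Omega)$ is a full subcategory of $\CO(\Omega)$.
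Applying the same argument to $G^{-1}$, we see that $G$ restricts to an
equivalence $\CU_\zeta(\Omega)\iso\CU_{\zeta'}(\Omega')$. It sends
$\nabla_k(\lambda)$ to $\nabla_k(\lambda')$, hence $L_\zeta(\lambda)$ to
$L_{\zeta'}(\lambda')$. Both sides are highest weight categories for the order
$\uparrow$, so Weyl and tilting modules correspond as well.
\end{proof}

\subsection{Characteristic $0$}
We take $k=\BC$. Let $\kappa$ be a negative rational number and $h^\vee$ the dual
Coxeter number. Consider modules of level $\kappa-h^\vee$ over the untwisted
affine Lie algebra of $\Gg$, where the level refers to the form for which long
roots have square length $2$. The Weyl modules are those induced from the
finite-dimensional simple $\Gg$-modules. Let $\CK_\kappa$ be the category of
modules of finite length whose composition factors are simple quotients of Weyl
modules. We put $\zeta_\kappa=\exp(\pi\sqrt{-1}/(D\kappa))$.

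We will use the following two results.
\begin{itemize}
\item[(KL)] If $\ell$ is large enough and $\kappa=-\ell/D$, there is an
equivalence $\CK_\kappa\simeq\CU_{\zeta_\kappa}$ that matches the Weyl modules of
the same highest weight (\cite{KL,Lu4}, cf.\ \cite[Theorem 7.1]{Ta}).
\item[(F)] Consider two non-critical blocks of category $\CO$ for symmetrizable
Kac-Moody algebras, containing antidominant weights with finite stabilizers. An
isomorphism of their integral Coxeter systems that matches these stabilizers
lifts to an equivalence of the blocks, compatible with the indexing of Verma
modules \cite{Fi1}.
\end{itemize}

\begin{thm}
\label{KLall}
For every simple Lie algebra $\Gg$ and every negative rational number $\kappa$,
there is an equivalence of highest weight categories
$\CK_\kappa\simeq\CU_{\zeta_\kappa}$ that matches the Weyl modules of the same
highest weight.
\end{thm}

\begin{proof}
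Write $-D\kappa=\ell/m$ in lowest terms. Then $\zeta_\kappa^2$ has order $\ell$.
The affine reflection attached to a root $\beta$ and an integer $j$ acts on the
finite part of a $\rho$-shifted weight of level $\kappa$ by
$$y\mapsto y-\bigl(\la y,\beta^\vee\ra-j\ell/(md_\beta)\bigr)\beta.$$
For $y\in X$, it is integral when $j\ell/(md_\beta)\in\BZ$, and the integers of
this form are the multiples of $\ell_\beta$. So the integral Weyl group is $\CW$.
Its simple reflections are those in the walls of the alcove
$$C^-=\{y\mid-\ell_\beta<\la y,\beta^\vee\ra<0\text{ for all }\beta\in\Phi^+\},$$
and the antidominant weights are the $\lambda$ with
$\lambda+\rho\in\overline{C^-}$. We obtain a decomposition
$\CK_\kappa=\bigoplus_\Omega\CK_\kappa(\Omega)$. Here $\CK_\kappa(\Omega)$ consists
of the objects of finite length, in the block of affine category $\CO$ attached
to $\Omega$, whose composition factors have highest weight in $X_+$.

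Choose $N$ prime to $D$ and large enough for (KL) to hold at
$\kappa'=-N\ell/D$. Let $\Omega'$ be the dilation of $\Omega$ (Example
\ref{dilation}). We have equivalences
$$\CK_\kappa(\Omega)\simeq\CK_{\kappa'}(\Omega')\simeq
\CU_{\zeta_{\kappa'}}(\Omega')\simeq\CU_{\zeta_\kappa}(\Omega),$$
given by (F), (KL) and Theorem \ref{main}. The composite preserves the highest
weights of simple modules, hence it matches the Weyl modules.
\end{proof}

Let $l$ be the length function and $P_{y,w}$ the Kazhdan-Lusztig polynomials of
$\CW$, for the simple reflections given by $C^-$.

\begin{cor}
\label{formula}
Let $\zeta\in\BC^\times$ be any root of unity. Let $\lambda\in X$ with
$\lambda+\rho\in\overline{C^-}$. Let $w\in\CW$ be such that
$w\cdot\lambda\in X_+$, with $w$ of minimal length in its coset modulo the
stabilizer of $\lambda$. Then
$$\ch L_\zeta(w\cdot\lambda)=\sum_{y\le w,\ y\cdot\lambda\in X_+}
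(-1)^{l(w)-l(y)}P_{y,w}(1)\,\ch V(y\cdot\lambda).$$
\end{cor}

\begin{proof}
We have $\zeta=\zeta_\kappa$ for some negative rational $\kappa$. By
\cite[Theorem 1.1]{KT}, the simple affine module of highest weight
$w\cdot\lambda$ has character
$\sum_{y\le w}(-1)^{l(w)-l(y)}P_{y,w}(1)\ch M(y\cdot\lambda)$, where $M(\mu)$ is
the affine Verma module. By Weyl's formula, the coefficient of an affine Weyl
module of highest weight $\mu\in X_+$ in this character is the coefficient of
$M(\mu)$. We conclude by Theorem \ref{KLall}.
\end{proof}

\begin{rem}
Theorem \ref{KLall} also identifies the tilting modules. So Soergel's
computation of their characters \cite{So}, which goes through the affine Lie
algebra, applies to quantum groups at every root of unity.
\end{rem}

\subsection{Positive characteristic}
In characteristic $p$, Theorem \ref{main} shows that the multiplicities of
simple modules in Weyl modules, and of Weyl modules in tilting modules, depend
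only on $p$, on the type of $\Phi^*$ and on the facets of the weights. In
particular, $\CU_\zeta$ depends only on $\ell$. These are analogues of the
translation, rescaling and Galois invariance results of \cite[\S5.2]{Rou}.

A weight $\lambda$ is {\em restricted} if
$0\le\la\lambda,\alpha_i^\vee\ra<\ell_{\alpha_i}$ for all $i$.

\begin{cor}
\label{mixed}
There is an integer $p_0$, depending only on $\Gg$, with the following property.
For every field $k$ of characteristic $p>p_0$ and every root of unity
$\zeta\in k^\times$, the formula of Corollary \ref{formula} holds whenever
$w\cdot\lambda$ is restricted.
\end{cor}

\begin{proof}
After division by $\ell$, there are at most two possibilities for $\Phi^*$. For
each of them, the restricted weights lie in a fixed bounded union of facets. So
finitely many facets occur as $\ell$ varies. For each one, choose a complex root
of unity $\zeta_0$ and a weight $\mu_0$ realizing it.

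The weight multiplicities of $L_{\zeta_0}(\mu_0)$ are the ranks of finitely many
matrices over $\BZ[\zeta_0]$. Choose $p_0$ so that these ranks and the orders of
the $\zeta_0$ are preserved by reduction in any characteristic $p>p_0$. By
Corollary \ref{formula}, the formula holds for the reductions of the pairs
$(\zeta_0,\mu_0)$.

Now let $\mu$ be a restricted weight for $\zeta\in k^\times$. We may assume that
$k$ is algebraically closed. The orbit of $\mu$ is similar to that of one of the
$\mu_0$, with $\mu'=\mu_0$. By Theorem \ref{main}, the two simple characters have
the same coefficients in the bases of Weyl characters. The coefficients in the
formula depend only on the facets, so it holds for $\mu$.
\end{proof}

\end{document}
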